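\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\bfR{\mathbb{R}}
\def\mcN{\mathcal{N}}
\def\mcM{\mathcal{M}}
\def\mcD{\mathcal{D}}

\title[Breakdown for 1.5D Vlasov--Maxwell]{Intersecting Characteristics and Finite-Time Breakdown for the one and one-half dimensional Vlasov--Maxwell System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q83, 35B44, 35L60, 82D10}
\keywords{Kinetic theory, Vlasov--Maxwell, singularity formation}

\begin{document}

\begin{abstract}
The nonrelativistic Vlasov--Maxwell system is studied with one space variable and two velocity variables. Glassey, Pankavich and Schaeffer showed that its solutions can lose regularity only at the velocities $|v_1|=1$, and left open whether this ever happens. We show that it does. There are smooth, compactly supported, neutral initial data for which $\partial_xB$ becomes unbounded in finite time, while the particle density, its support and the fields stay bounded. For any fixed smooth background of positive total charge, such data are dense in every $C^k$ norm.
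\end{abstract}

\maketitle

\section{Introduction}

When collisions can be neglected, the ions of a plasma are described by a density $f(t,x,v)\ge0$ that is transported by its own electromagnetic field. With the speed of light equal to one, this leads to the Vlasov--Maxwell system
\begin{equation}\tag{VM}\label{VM}
\left\{\begin{gathered}
\partial_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_vf=0,\\
\partial_tE=\nabla\times B-j,\quad \partial_tB=-\nabla\times E,\quad \nabla\cdot E=\rho,\quad\nabla\cdot B=0,
\end{gathered}\right.
\end{equation}
where $\rho$ and $j$ are the charge and current densities. In the relativistic version the particle velocity is $v/\sqrt{1+|v|^2}$, so particles never keep pace with light. See \cite{Glassey} for background.

Both versions have global weak solutions \cite{DPL}. In the relativistic case, classical solutions persist while momenta remain bounded \cite{GlStr}, a fact explained in \cite{BGP} as a smoothing effect of the gap between particle and wave speeds. Global regularity in one and one-half dimensions was proved in \cite{GS}, and a proof in three dimensions has recently been announced \cite{OAI}. System \eqref{VM} has no such gap, and much less is known about it. There are global results for reduced laser-plasma models \cite{CL}, for special data in a model with a transport field \cite{NAP}, and in the presence of Fokker--Planck collisions \cite{PS}.

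The simplest form of \eqref{VM} with a magnetic field has $x\in\bfR$ and $v\in\bfR^2$:
\begin{equation}\tag{1.5D VM}\label{15}
\left\{\begin{gathered}
\partial_tf+v_1\partial_xf+(E_1+v_2B)\partial_{v_1}f+(E_2-v_1B)\partial_{v_2}f=0,\\
\partial_xE_1=\rho=\int f\,dv-b(x),\qquad\partial_tE_1=-j_1,\qquad j=\int vf\,dv,\\
\partial_tE_2=-\partial_xB-j_2,\qquad\partial_tB=-\partial_xE_2.
\end{gathered}\right.
\end{equation}
Here $b$ is a given background, and $f,E_2,B$ take initial values $f^0,E_2^0,B^0$. The data are \emph{neutral} if $\iint f^0=\int b$, and then $E_1$ is taken to vanish at $\pm\infty$. The closest earlier work is that of Glassey, Pankavich and Schaeffer \cite{GPS}. They bounded the support of $f$ and the fields on finite time intervals, bounded $\nabla_{x,v}f$ on each set $\{||v_1|-1|>\epsilon\}$, and obtained global solutions for data with a symmetry in $v_2$. They left open whether all data give global classical solutions, and we know of no later answer. We prove that the answer is negative, even for $C_c^\infty$ data.

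The mechanism is as follows. In a frame moving with speed one, a right-moving wave is a static potential for the particles. A saddle point of this potential stretches a small packet into an exponentially thin filament. The filament folds at a turning point, which is the same for all values of $v_2$. If a weak left-moving wave holds the fold almost still, its current leaves a much steeper pattern in the right-moving wave. This pattern provides the saddle point for the next packet, and the durations of the steps are summable.

The plan of letting each scale amplify the next comes from the layer cascades of C\'ordoba, Mart\'inez-Zoroa and Zheng in fluid mechanics \cite{CMZZ,CMZ}; see \cite{Zheng} for a recent unforced version. Our integration by parts in $v_1$ is of the kind used in \cite{GlStr,BGP}. From \cite{GPS} we take the support bound, the use of the conserved momentum, and the idea of estimating $\partial_xB$ after integration along a particle path.

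Section 2 states the results and collects the \emph{a priori} estimates. Section 3 constructs the data, Section 4 carries out the induction on scales, and Section 5 analyzes a single amplification. A \emph{classical} solution is a $C^1$ solution for which $f$ has compact support on compact time intervals. The letter $C$ denotes a constant that may change from line to line. From Section 3 on it depends only on the fixed profile functions, and $X\asymp Y$ means $C^{-1}Y\le X\le CY$.

\section{Main results and \emph{a priori} estimates}

We begin with the local theory, in a form that does not require neutrality.

\begin{lemma}\label{L1}
Let $b,f^0,E_2^0,B^0$ be smooth and compactly supported with $f^0\ge0$, and let $E_1(0,\cdot)$ be any primitive of $\rho(0,\cdot)$. Then \eqref{15} has a maximal smooth solution on an interval $[0,T^*)$, and every classical solution with these data agrees with it. Moreover:
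\begin{enumerate}
\item[(a)] For finite $T\le T^*$, the fields and the supports of $f,E_2,B$ are bounded on $[0,T)$.
\item[(b)] If $T^*<\infty$, then $\partial_xB$ is unbounded on $[0,T^*)\times\bfR$.
\item[(c)] For data supported in a fixed compact set, $T^*$ is lower semicontinuous, and the solution depends continuously on the data in $C^\infty$ on compact subintervals of $[0,T^*)$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{T1}
Let $b\in C_c^\infty(\bfR)$, and let $(f^0,E_2^0,B^0)$ be smooth, compactly supported, neutral data with $0\le f^0\not\equiv0$. For every $k$, every $C^k$ neighborhood of these data contains data of the same kind, with the same $b$, for which $T^*<\infty$. The perturbed data admit no global classical solution.
\end{theorem}

This will be deduced from a single example.

\begin{theorem}\label{T2}
Let $b=0$ and $E_1(t,+\infty)=0$. There are smooth, compactly supported data with $f^0\ge0$ and $T^*\le1$.
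\end{theorem}

\begin{remark}
For the data of Theorem \ref{T1}, $\nabla_{x,v}f$ is unbounded, since otherwise $\partial_xB$ would be bounded. Hence the bound of \cite[Theorem 2.2]{GPS} on $\{||v_1|-1|>\epsilon\}$ cannot be made uniform in $\epsilon$.
\end{remark}

\begin{remark}
Multiplying $f$ by an even bump function of $v_3$ with integral one gives solutions of \eqref{VM}, with background $b$, that break down on $\bfR\times\mathbb T^2$. We make no claim about finite-energy data on $\bfR^3$. The proof of Theorem \ref{T2} is indirect and does not give a blow-up profile.
\end{remark}

Before the proofs we change variables. Define $A$ by $A(0,x)=\int_0^xB^0$ and $\partial_tA=-E_2$, so that $\partial_xA=B$. Put
$$y=x-t,\qquad w=v_1-1,\qquad p=v_2+A,\qquad G=B-E_2.$$
In the variables $(t,y,w,p)$ we have $\partial_tA=G$, and the characteristics are
\begin{equation}\label{char}
\dot y=w,\qquad\dot w=F:=E_1+(p-A)B,\qquad\dot p=0.
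\end{equation}

\begin{proof}[Proof of Lemma \ref{L1}]
For neutral data, the bounds on the fields and on the support of $f$ are \cite[Lemma 2.1]{GPS}. That proof uses neutrality only to bound the kinetic energy. In general $E_1$ is bounded by conservation of charge, and
$$\frac d{dt}\Big(\iint|v|^2f+\int(E_2^2+B^2)\Big)=2\int E_1j_1\le C\Big(\iint|v|^2f\Big)^{1/2},$$
so the same proof applies. The supports of $E_2\pm B$ are bounded by integration along light rays.

Let $N_k(t)$ be the $C^k$ norm of $(f,E,B)(t)$. While the supports are bounded, integration along characteristics and light rays gives $N_k(t)\le N_k(0)+C_k\int_0^t(1+N_1)N_k$. The supremum norm of the difference of two solutions obeys a linear Gronwall inequality whose constant involves $N_1$ of only one of them. The usual iteration and interpolation now give existence, uniqueness, (c), and continuation while $N_1$ is bounded. Finally, if $\partial_xB$ is bounded then so are the derivatives of $F$ on the support. By \eqref{char}, $\nabla f$ is bounded, and hence so is $N_1$. This gives (b).
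\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}, assuming Theorem \ref{T2}]
The system with $b=0$ is invariant under $(f,E,B)\mapsto(\mu^2f,\mu E,\mu B)(\mu t,\mu x,v)$. Taking $\mu$ small, we obtain data with finite lifespan, small $C^k$ norm and small mass $m_\mu$. The field $E_1$ of this solution equals $-m_\mu$ to the left of its support.

Now multiply the given $f^0$ by $1-m_\mu/\iint f^0$, and solve with the background $b$ and $E_1(t,-\infty)=0$. For this second solution, $E_1=-m_\mu$ to the right of the supports. Let $T<\infty$ be the smaller of the two lifespans. By Lemma \ref{L1}(a), we may translate the first solution so far to the right that the two supports stay apart on $[0,T)$. They then fit together into a neutral solution, for which $\partial_xB$ is unbounded on $[0,T)$.
\end{proof}

From now on $b=0$ and $E_1(t,+\infty)=0$. We write the initial fields as
\begin{equation}\label{fielddata}
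B^0=B_*(x)+\beta(x/2),\qquad E_2^0=B_*(x)-\beta(x/2),
\end{equation}
and split $f$ into nonnegative \emph{packets} $g$, each transported by \eqref{char}. Let $\rho_g=\iint g\,dw\,dp$ and $j_g=\iint(p-A)g\,dw\,dp$, and set
$$E_g=-\int_y^\infty\rho_g,\qquad G_g=\int_0^tj_g(s,y+2(t-s))\,ds,\qquad D_g=\int_0^tj_g(s,y)\,ds.$$
Integrating the Maxwell equations along light rays gives $E_1=\sum E_g$ and
\begin{equation}\label{rep}
G=2\beta(t+\tfrac y2)+\sum G_g,\qquad B=B_*(y)+\beta(t+\tfrac y2)+\tfrac12\sum(G_g-D_g).
\end{equation}
Fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$\theta_\omega(w)=\frac{1-\chi(w/\omega)}w,\qquad\alpha_g=\int\sup_{y,w}g\,dp,\qquad\Gamma_g(t)=\int\sup_{y,w}|\nabla_{y,w}g|\,dp.$$

\begin{lemma}\label{L2}
Suppose that $t\le1$, and that $|y|,|w|\le1$ and $|p-A|\le2$ on the support of $g$. Then
\begin{equation}\label{sup}
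|E_g|+|G_g|\le C\int_y^\infty\rho_g(t),\qquad|E_g|+|G_g|+|D_g|+|j_g|+|\partial_yE_g|\le C\alpha_g.
\end{equation}
If also $|E_1|+|B|+|G|\le1$, then $|\partial_yG_g|\le C\alpha_g$, and for a time interval $I$ and $0<\omega\le1$,
\begin{equation}\label{avg}
\partial_y\int_Ij_g\,dt=\int_I\iint(p-A)\big(\chi(\tfrac w\omega)\partial_yg+F\theta_\omega'g\big)\,dw\,dp\,dt+O\big(\alpha_g\log\tfrac2\omega\big).
\end{equation}
In particular, if $\bar F(t,y)$ is the supremum of $|F|$ on the part of the support above $y$,
\begin{equation}\label{avg2}
\Big|\partial_y\int_Ij_g\,dt\Big|\le C\Big(\omega\int_I\Gamma_g\,dt+\frac{\alpha_g}\omega\int_I\bar F\,dt+\alpha_g\log\frac2\omega\Big).
\end{equation}
The first term may be dropped if $|w|\ge2\omega$ on that part of the support.
\end{lemma}

\begin{proof}
A particle crosses the ray defining $G_g(t,y)$ at most once, with relative speed $w+2\ge1$, and it then lies to the right of $y$ at time $t$. This gives the first bound in \eqref{sup}, and the others are immediate. Along the ray, $(w+2)\partial_yg=-\frac d{ds}g-F\partial_wg$, and integration by parts bounds $\partial_yG_g$. For \eqref{avg}, write $(1-\chi(w/\omega))\partial_yg=-\theta_\omega(\partial_tg+F\partial_wg)$ and integrate by parts in $t$ and $w$. Since $\int|\theta_\omega'|\le C/\omega$, \eqref{avg2} follows.
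\end{proof}

We record one more identity. For a function $\mcD(t,y)$, let $Q=-\frac12(p-A)\theta_\omega(w)\mcD$. Along a characteristic on which $F$ and $\frac d{dt}A$ are bounded,
\begin{equation}\label{Q}
-\tfrac12(p-A)\partial_y\mcD=\dot Q-\tfrac12(p-A)\chi(\tfrac w\omega)\partial_y\mcD+O\big(\omega^{-2}(|\mcD|+|\partial_t\mcD|)\big).
\end{equation}
If $\partial_yF=P+\dot Q$ along the characteristic, then a variation $\xi$ of $y$ at fixed $p$, together with $\xi_1=\dot\xi-Q\xi$, satisfies
\begin{equation}\label{lin}
\dot\xi=Q\xi+\xi_1,\qquad\dot\xi_1=(P-Q^2)\xi-Q\xi_1.
\end{equation}

\section{Construction of the initial data}

To prove Theorem \ref{T2} we assume the contrary: \emph{$T^*>1$ for all smooth compactly supported data with $f^0\ge0$.}

\subsection*{Scales}
For $n\ge n_0$, with $n_0$ large, set
$$\lambda_n=e^{n!},\quad\ell_n=\lambda_{n+2}^{-1},\quad W_n=\lambda_{2n}^{-1},\quad h_n=\lambda_{2n+1}^{-1},\quad e^{-K_n}=\frac{h_{n+1}}{h_n\lambda_n\ell_n}.$$
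Each term of the list
\begin{equation}\label{list}
K_{n+1},\ \lambda_{n-1},\ \lambda_n,\ \lambda_{n+1},\ \ell_n^{-1},\ W_n^{-1},\ h_n^{-1},\ W_{n+1}^{-1},\ h_{n+1}^{-1}
\end{equation}
exceeds any given power of the preceding one when $n_0$ is large. We use this constantly. The notation $o(1)$ refers to $n_0\to\infty$, uniformly in everything else. When $n$ is fixed we drop it from $\lambda,\ell,W,h,K$ and write
$$\Lambda=\lambda_{n+1},\quad\epsilon=e^{-K},\quad\delta=\ell\epsilon,\quad r=\frac{h_{n+1}}{h_n}=\lambda\delta,\quad K_0=K-4\log\Lambda,\quad K_1=K+\Lambda^{-1}.$$
Let $\tau_n=\Lambda^{-10}$, $L_n=\lambda^{-1/3}$, $T_{n_0}=0$, and
$$S_n=T_n+\lambda^{-1/2}K_1,\qquad T_{n+1}=S_n+2\tau_n+L_n.$$
Thus $T_n<1$ for all $n$. The interval $[T_n,T_{n+1}]$ consists of the \emph{amplification} $[T_n,S_n]$, a \emph{kick} of length $\tau_n$, a \emph{coast} of length $L_n$, and a second kick. Let $V_n(t)$ equal $0$ before the first kick, $-3W$ during the coast, and $-W$ after the second kick. It changes only in the middle third of each kick, following a fixed smooth monotone profile that is symmetric about the midpoint.

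Fix a function $\Psi$ with $\Psi+3\in C_c^\infty(\bfR)$, $|\Psi'|\le1$, $\Psi(z)=z$ on $[-2,2]$ and $\Psi\le-2$ on $(-\infty,-2]$. We also require that for some $z_*>4$,
$$\int_0^z\Psi>0\ \text{ for }0<z<z_*,\qquad\int_0^{z_*}\Psi=0,\qquad\Psi=-3\ \text{ on }[z_*-1,\infty).$$
This holds if $\Psi$ stays positive long enough before it descends to $-3$.

\subsection*{The data}
Fix $N\ge n_0$. For $n_0\le n\le N$ the parameters are
$$\mathbf z_n^\pm\in[-1,1]^2,\qquad a_n\in[C_0^{-1},C_0],\qquad c_n\in[1,5],\qquad d_n\in[z_*-\tfrac12,z_*+\tfrac12],$$
and a function $e_n\in C^\infty$, supported in $[K,K_1+\ell]$, with $|e_n^{(i)}|\le C_i'\epsilon\ell^{-2i-4}$ for all $i$. The absolute constants $C_0$ and $C_i'$ are fixed below. The parameters form a compact convex subset of a Fr\'echet space.

Put $y_{n_0}=0$ and $y_{n+1}=y_n+h_nd_n$. In \eqref{fielddata} take
\begin{gather*}
B_*(y)=\lambda_{n_0}h_{n_0}\Psi(y/h_{n_0})\,\chi(y/h_{n_0}^{1/2}),\\
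\beta(s)=\sum_n\Big[V_n'(s-\tfrac{y_n}2)+\lambda_nh_ne_n\big(\lambda_n^{1/2}(s-\tfrac{y_n}2-T_n)\big)\Big].
\end{gather*}
There are two packets of each level $n$. The \emph{layer} has initial value
$$a_n\lambda^3\Lambda^2\delta^{1/2}h^{-2}\,\chi\Big(\frac{|(y,w)-\mathbf z_n^+|}{h\ell}\Big)\chi\Big(\frac{p-1}{h^2}\Big).$$
The \emph{beam} is the multiple of $\chi(|(y,w)-\mathbf z_n^-|/W^2)\,\chi((p+1)/W^2)$ with mass $c_n\lambda hW$. By \eqref{list},
\begin{equation}\label{amp}
\alpha_g\le h_{n+1}^{2/5}\ \text{ (layer)},\qquad\alpha_g\le h_n^{2/5}\ \text{ (beam)},\qquad\Gamma_g(0)\le h_n^{1/3}\ \text{ (both)}.
\end{equation}
Each amplitude is smaller than any given power of the scale on which it varies, once $n$ is large. Hence the data are bounded in every $C^k$ and supported in a fixed compact set, uniformly in $N$ and the parameters. Also $|\beta'|\le1$.

Our goal is to reproduce $\Psi$ at every level. With $\eta_n=\lambda_{n-1}^{-1/4}$ and
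$$\Psi_n(z)=(\lambda_nh_n)^{-1}\big((1-A)B\big)(T_n,y_n+h_nz),$$
the desired property is
\begin{equation}\tag{P$_n$}
\Psi_n(0)=0,\qquad|\Psi_n'(z)-\Psi'(z)|\le\eta_n\ \text{ for }|z|\le K_n^3.
\end{equation}
It holds for $n=n_0$ by the choice of $B_*$.

The \emph{level $n$ variables} are obtained by replacing
$$t,\ y,\ w,\ f,\ (F,B,D_g)\quad\text{with}\quad\lambda^{1/2}(t-T_n),\ \frac{y-y_n}h,\ \frac w{h\lambda^{1/2}},\ \frac f\lambda,\ \frac{(F,B,D_g)}{\lambda h}.$$
We keep the same letters and always say when these variables are in use. In them \eqref{avg}--\eqref{lin} keep their form, and the logarithmic error is $O(K\alpha_g)$ for $\omega\ge\epsilon$. In these variables define the potential frozen at time $t$,
$$U_p^t(y)=\frac{(p-A(t,y))^2-(p-A(t,0))^2}{2\lambda h^2}.$$
The numerator factors as $(A(t,0)-A(t,y))(2p-A(t,0)-A(t,y))$. So for $|A|\le\frac12$ and $|p-1|\le2h^2$,
\begin{equation}\label{coh}
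U_p^t=(1+O(h^2))\,U_1^t.
\end{equation}
This is why all particles of a layer turn at the same point.

\subsection*{Choice of the parameters}
We define a continuous map of the parameter set into itself, using the solution on $[0,1]$. To \emph{truncate} a number to an interval means to replace it by the nearest point of the interval. In the definitions below, $\Psi_n$ is replaced by the primitive, vanishing at $0$, of $\Psi_n'$ truncated to $[\Psi'-\eta_n,\Psi'+\eta_n]$. This changes nothing on $|z|\le K_n^3$ when (P$_n$) holds. Let $\bar v$ be $1-A(T_n,y_n)$ truncated to $[\frac12,2]$.

Consider the equation $\ddot z=\Psi_n(z)$, with potential $U(z)=-\int_0^z\Psi_n$. Let $z_\circ$ be the zero of $U$ near $z_*$, and let $\Phi=U'(z_\circ)=3+o(1)$. Let $\gamma(s)$ be the phase curve that starts at $z=-1$ and tends to the saddle point $(0,0)$. On the zero-energy orbit that turns at $z_\circ$, let $u(\sigma)$ be the speed at time $\sigma$ before the turn, and let $\sigma_1$ be the travel time from $1$ to $z_\circ$. Set
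$$\Theta(H)=\sigma_1+\int_{-1}^1\frac{dz}{\sqrt{2(H-U(z))}}.$$
Since $U=-\frac12z^2(1+O(\eta_n))$ on $[-2,2]$ and $\eta_nK=o(1)$, we have for $\epsilon^2\le H\le1$
\begin{equation}\label{Theta}
\Theta=\log\tfrac1H+O(1),\qquad-\Theta'\asymp H^{-1},\qquad|\Theta''|\le CH^{-2}.
\end{equation}
Let $H_*=\Theta^{-1}$ be the inverse function, and $\kappa=-\Theta'(H_*(K))\asymp\epsilon^{-1}$.

Next let $\varphi(\zeta)=\frac1\pi\int_\zeta^\infty\Psi'(z)(z-\zeta)^{-1/2}dz$. This is smooth and bounded, it vanishes for large positive $\zeta$, and by Abel's formula
\begin{equation}\label{abel}
\int_z^\infty\varphi(\zeta)(\zeta-z)^{-1/2}d\zeta=-\Psi(z)-3.
\end{equation}
Fix $C_\Psi\ge1+\sup|\varphi|$. Let $\zeta(t)$ decrease from $\lambda$ to $-\lambda$ on $[K,K_1]$ according to $dt=-c_\zeta(C_\Psi+\varphi(\zeta))\,d\zeta$, where $c_\zeta\asymp(\lambda\Lambda)^{-1}$, and let it be constant afterwards. Let $\mcM$ be the convolution of
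$$\big(\epsilon+\Phi r\zeta(t)-H_*(t)\big)\mathbf 1_{[K,K+1]}(t)$$
with a standard mollifier supported in $[0,\ell^2]$. Then $|\mcM^{(i)}|\le C_i\epsilon\ell^{-2i}$, $\mcM=0$ for $t\le K$, and
\begin{equation}\label{M}
\mcM=\epsilon+\Phi r\zeta-H_*+O(\ell^2\epsilon)\quad\text{on }[K+\ell^2,K_1].
\end{equation}
The map is given by three rules.

\smallskip\noindent\emph{Rule 1.} The new $e_n$ solves
\begin{equation}\label{volt}
\bar v\int_{-\infty}^tu(t-s)e_n(s)\,ds=\mcM(t)\quad\text{for }t\le K_1.
\end{equation}
Since $u(0)=0$, $u'(0)=\Phi$ and $|u''|\le C$, this is the Volterra equation $\Phi e_n+u''*e_n=\mcM''/\bar v$. We solve it by its Neumann series and cut off smoothly on $[K_1,K_1+\ell]$. Derivatives commute with the convolution, so $e_n$ obeys the required bounds for suitable $C_i'$.

\smallskip\noindent\emph{Rule 2.} For $t\in[T_n,T_{n+1}]$, let $\hat F^\pm(t,y)$ be $F(t,y,\pm1)$ truncated to the interval with center $\pm V_n'(t)$ and radius
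$$\lambda_{n_0}^{-1}|V_n'(t)|+\lambda_{n-1}^4|y-y_n|+h_n^{1/3}.$$
The \emph{guide} of a packet solves $\ddot y=\hat F^\pm$ backward in time. For the layer of level $n$ we use the sign $+$ and start at time $T_n$ from the point $\gamma(0)$ in level $n$ variables. For the beam we use the sign $-$ and start at time $T_{n+1}$ from $(y_{n+1}-W\tau_n/6,-W)$. The new $\mathbf z_n^\pm$ are the values of the guides at $t=0$.

\smallskip\noindent\emph{Rule 3.} In level $n$ variables, let $\psi_p(s)$ be the value of the layer at time $0$ at the point $(\gamma(s),p)$ if $|s|\le\frac12$, and $0$ otherwise. Define
$$\Delta_a=\frac\lambda\Lambda\,\frac{\bar v^2c_\zeta}{\sqrt{2\Phi}\,\kappa r^{3/2}}\iint\psi_p\,ds\,dp-1,\qquad\Delta_d=U_1^{K_0}(d_n)-\epsilon,$$
and, in the original variables, $\Delta_c=B(T_{n+1},y_{n+1})/(\lambda h)$. Replace $a_n,c_n,d_n$ by $a_n-\Delta_a$, $c_n-\Delta_c$, $d_n-\Delta_d$, truncated to their intervals. At a fixed point, a given $\Delta$ vanishes provided it is known to be negative when its parameter is the left endpoint and positive when it is the right endpoint.

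\begin{lemma}\label{L3}
For all parameters, the following hold on $[T_n,T_{n+1}]$.
\begin{enumerate}
\item[(a)] A guide of level greater than $n$, with sign $\pm$, has $w=\pm(V_n+W)+o(W)$. Until the end of the first kick, $y-y_n=\pm(2+o(1))WL_n$.
\item[(b)] The guide of beam $n$ has $w=-V_n-2W+o(W)$. Until the end of the first kick, $y-y_n=-(1+o(1))WL_n$. It reaches $y_{n+1}$ only during the second kick, when it crosses twice with speed $(1+o(1))W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Argue backward in $n$. At time $T_{n+1}$ the guides in (a) have $|y-y_n|+|w|\le Ch_n$. While $|y-y_n|\le CWL_n$, the quantity $w\mp V_n$ varies by at most $C(\lambda_{n_0}^{-1}W+\lambda_{n-1}^4WL_n^2+h^{1/3})=o(W)$. This gives the velocities. The positions follow by integration, since the coast is much longer than the other three intervals. By the symmetry of $V_n$, the beam's guide begins and ends the second kick at $y_{n+1}-W\tau_n/6+o(W\tau_n)$. Its velocity is $(1+o(1))W$ in the first third of the kick and $-(1+o(1))W$ in the last, and it lies to the right of $y_{n+1}$ in between.
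\end{proof}

In particular $\mathbf z_n^\pm=O(W_{n_0})$, so the map preserves the parameter set. It is continuous by Lemma \ref{L1}(c), and the Schauder--Tychonoff theorem gives a fixed point. The next two sections prove the following.

\begin{lemma}\label{L4}
If $n_0$ is a sufficiently large absolute constant, then at every fixed point \emph{(P$_n$)} holds for $n_0\le n\le N+1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T2}]
The data constructed above, for all $N$, form a precompact set in $C^\infty$. By our assumption and Lemma \ref{L1}(c), $\partial_xB$ is bounded on $[0,1]\times\bfR$ uniformly in $N$. But (P$_{N+1}$) gives $|\partial_xB|\ge\lambda_{N+1}/2$ at some point. This is a contradiction for large $N$.
\end{proof}

\section{Induction on the scales}

We now prove Lemma \ref{L4}. Let $t^*\le T_{N+1}$ be maximal such that on $[0,t^*]$:
\begin{enumerate}
\item[(B1)] $|y|,|w|\le1$ on the support of $f$, and $|A|\le\frac12$ for $|y|\le1$;
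\item[(B2)] $|\partial_yD_g|\le\lambda_{n+1}^3$ for layer $n$ when $t\ge T_n$, and $|\partial_yD_g|\le h_n^{1/4}$ for layer $n$ when $t\le T_n$ and for beam $n$ at all times.
\end{enumerate}
We shall improve these bounds, so that $t^*=T_{N+1}$. All times below are at most $t^*$. By \eqref{rep}, \eqref{sup} and \eqref{amp}, $|E_1|+|B|+|G|\le W_{n_0}^{1/2}$. Hence $|A|\le2W_{n_0}^{1/2}$ for $|y|\le1$, and all of Lemma \ref{L2} applies. We regard $-2B_*$ as the term $D_g$ of a layer of level $n_0-1$, since it obeys the same bounds.

Call a packet of level $k$ \emph{retired} if, for all $t\ge T_{k+1}$, it satisfies $w\le-W_k/2$ and $y\le y_{k+1}-W_k\tau_k/8$. By \eqref{sup}, such a packet then has $E_g=G_g=\partial_tD_g=0$ in the \emph{windows} $|y-y_n|\le K_n^3h_n$ for all $n>k$. The induction hypothesis at time $T_n$ consists of three statements:
\begin{enumerate}
\item[(i)] (P$_n$) holds.
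\item[(ii)] All packets of level less than $n$ are retired.
\item[(iii)] On $[0,T_n]$, the center of each packet of level at least $n$ follows its guide. On the supports of these packets, the derivative of the flow in $(y,w)$ is $I+O(\sum_{k<n}\lambda_k^{-1/4})$, and its derivative in $p$ is bounded.
\end{enumerate}

\subsection*{The force}
We claim that for all $t\ge T_n$ and $|y|\le1$,
\begin{equation}\label{macro}
|F-(p-A)V_n'(t)|\le C\lambda_{n-1}^3|y-y_n|+Ch_n^{2/5}.
\end{equation}
Call the layers of level at most $n-2$ and the beams of level at most $n-1$ \emph{old}. The other packets contribute $O(h_n^{2/5})$ to the fields, by \eqref{amp}. The fields of the old packets have Lipschitz constant $C\lambda_{n-1}^3$, by (B2) and Lemma \ref{L2}. At $y_n$, their part of $E_1$ vanishes and their part of $B$ is constant in time. Since $B(T_n,y_n)=0$, that constant is $O(h_n^{2/5})$. Finally, $\beta(t+y_n/2)=V_n'(t)+O(h_n)$ and $|\beta'|\le1$. This proves \eqref{macro}.

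So the truncation in Rule 2 is inactive on $[T_n,T_{n+1}]$, and the centers keep following their guides.

\subsection*{The waiting packets}
Consider beam $n$ and the packets of higher level, for as long as each stays within $CW^2$ of its guide. During the kicks, $|\partial_yF|\le C\Lambda^3$ by (B2). During the amplification and the coast, $|w|\ge W/2$ by Lemma \ref{L3}. There we apply \eqref{Q} with $\omega=W/4$, taking for $\mcD$ the sum of the $D_g$ of layers $n-1$ and $n$. This gives $\partial_yF=P+\dot Q$ with $|P|\le C\lambda_{n-1}^3$ and $|Q|\le h^{1/3}$. By \eqref{lin}, the derivative of the flow from time $T_n$ is
$$I+O(\lambda_{n-1}^3L_n+\Lambda^3\tau_n)=I+O(\lambda_n^{-1/4}).$$
The derivative in $p$ is bounded because $\partial_pF=B$. Hence these packets do stay within $CW^2=o(W\tau_n)$ of their guides, and Lemma \ref{L3} describes all their particles. This gives (iii) at the next level. It also gives $\Gamma_g\le2\Gamma_g(0)$, so $|\partial_yD_g|\le Ch_k^{1/3}$ for a waiting packet of level $k$, which improves (B2).

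\subsection*{The amplification}
Use level $n$ variables, and let $\alpha,\Gamma,\rho,j$ refer to layer $n$. By (iii), at time $0$ the layer lies within $C\ell$ of $\gamma(0)$. For $|p-1|\le h^2$ it equals its maximum on an ellipse about $\gamma(0)$ with semiaxes $\ell/2$ and $\ell\lambda^{-1/2}/2$, and it vanishes outside six times that ellipse. Therefore
\begin{equation}\label{init}
\alpha\asymp a_n\lambda^2\Lambda^2\delta^{1/2},\qquad\Gamma(0)\le C\lambda^{1/2}\alpha/\ell,\qquad\iint\psi_p\,ds\,dp\asymp\alpha\ell\lambda^{-1/2}.
\end{equation}
It follows that $\Delta_a+1\asymp a_n$, with constants independent of $C_0$. We fix $C_0$ so large that Rule 3 gives $\Delta_a=0$. The next lemma is proved in Section 5.

\begin{lemma}\label{L5}
In level $n$ variables let $D=\int_0^tj$. For $0\le t\le K_1$, the layer satisfies $|w|\le CK$, $|y|\le CK^2$, $\Gamma(t)\le\lambda\alpha e^t/\ell$ and $|\partial_yD|\le\lambda^5\Lambda^2$. If $S_n\le t^*$, then for $|z|\le K_{n+1}^3$,
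\begin{equation}\label{profile}
-\tfrac12\bar v\,\partial_yD(K_1,d_n+rz)=\frac\Lambda\lambda\big(\Psi'(z)+O(\lambda^{-1/2})\big).
\end{equation}
\end{lemma}

\subsection*{Removal of the layer}
Return to the original variables, keeping $\alpha$ for the quantity in \eqref{init}. Until the end of the first kick, all beams lie to the left of $y_n$. So only layers of level at least $n$, together with $\beta$, change the fields at $y_n$. With (B2) this gives, during the first kick,
$$|F-(p-A)V_n'(t)|\le C\Lambda^3(|y-y_n|+h).$$
Since $\Lambda^3\tau_n=\Lambda^{-7}$ and $V_n$ is monotone there, the particles of layer $n$ have $w=(1+o(1))V_n(t)+o(\lambda h)$.

Let $I$ be the part of the kick on which $V_n\ge-\lambda h$. On $I$ we have $\int\bar F\,dt\le C\lambda h$. We also have $\Gamma_g\le C\lambda^2\alpha/(\delta h)$, because the flow during a kick has derivative $I+o(1)$. So \eqref{avg2}, with $\omega=h(\delta/\tau_n)^{1/2}$, bounds the contribution of this interval to $\partial_yD_g$ by
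$$C\lambda^2\alpha(\tau_n/\delta)^{1/2}\le C\lambda^4\Lambda^{-3}.$$
After that the layer has $w\le-\lambda h/2$ until the kick ends. From then on, \eqref{macro} gives $w=V_n+o(W)$ for all later times. By \eqref{avg2} with $\omega=h$, these times contribute $O(h_{n+1}^{2/5}/h)$. Thus
\begin{equation}\label{rest}
\text{times outside }[T_n,S_n]\text{ contribute }O(1)\text{ to }\partial_yD_g\text{ for layer }n.
\end{equation}
The amplification contributes at most $\lambda^6\Lambda^2$, so (B2) is improved for this layer, and the layer is retired.

By \eqref{macro}, beam $n$ has $w=-W+o(W)$ after $T_{n+1}$, so it is retired too. These times add at most $Ch^{2/5}/W$ to its $\partial_yD_g$. All packets satisfy $|y|+|w|\le CW_{n_0}$, which improves (B1).

\subsection*{The next profile}
Suppose $T_{n+1}\le t^*$. By (P$_n$), $B(T_n,y_{n+1})=-(3+o(1))\lambda h$. Each particle of beam $n$ crosses $y_{n+1}$ twice, with speed $(1+o(1))W$ and $p-A=-1+o(1)$. By \eqref{rep}, the beam adds $(1+o(1))c_n\lambda h$ to $B$ at that point. All other changes between $T_n$ and $T_{n+1}$ are $O(h_{n+1}^{2/5})$. Hence $\Delta_c=c_n-3+o(1)$, and Rule 3 gives $B(T_{n+1},y_{n+1})=0$.

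In the new window, \eqref{rest} and (B2) show that $\partial_yB$ differs by $O(\lambda^3)$ from the contribution of layer $n$ during its amplification. Also $1-A=\bar v+O(W)$ there. So \eqref{profile} yields
$$\Psi_{n+1}'=\Lambda^{-1}\big((1-A)\partial_yB-B^2\big)=\Psi'+O(\lambda_n^{-1/2}),$$
which proves (P$_{n+1}$). This completes the induction and the proof of Lemma \ref{L4}. \qed

\section{Amplification at a saddle point}

It remains to prove Lemma \ref{L5}. Throughout this section we use level $n$ variables and work in the window $|y|\le K^3$. We write $f$ for layer $n$, and $X\lesssim Y$ for $X\le\Lambda^CY$. Put $m=\alpha\ell$. By \eqref{init},
\begin{equation}\label{small}
\alpha\lesssim\ell^{1/2}\sqrt\epsilon,\qquad m\lesssim\ell^{3/2}\sqrt\epsilon.
\end{equation}

\subsection*{Step 1: the force}
The retired packets and all beams lie to the left of the window, so they do not change the fields in it. The later layers lie to the right, and their fields are $O(h\epsilon)$. The only part of $\beta$ present is the one containing $e_n$. Let
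$$\mcN(t,y)=\int_t^{K_1}\rho(s,y)\,ds+\sup_{t\le s\le K_1}\int_y^\infty\rho(s,y')\,dy'.$$
From \eqref{rep}, \eqref{sup} and $\partial_tA=G$ we obtain, for $t_0\in\{0,K_0\}$ and $|p-1|\le2h^2$,
\begin{equation}\label{force}
|F+\partial_yU_p^{t_0}-\bar ve_n(t)|\le C\mcN(\min(t,t_0),y)+h^{1/2}\epsilon.
\end{equation}
As long as $|w|\le CK$ on the layer, $\rho\le CK\alpha$ and $\mcN\le CK^2\alpha$. Hence
\begin{equation}\label{force2}
F=-\partial_yU_p^0+O(K^2\alpha)=(1+O(h^2))\Psi_n(y)+O(\epsilon^{2/5}).
\end{equation}
This is bounded, so $|w|\le CK$ and $|y|\le CK^2$ follow by continuity. Also $\Delta_d=3(d_n-z_*)+o(1)$. So Rule 3 gives $U_1^{K_0}(d_n)=\epsilon$, and $|d_n-z_\circ|\le C\epsilon^{2/5}$. By \eqref{coh},
\begin{equation}\label{wall}
U_p^{K_0}(y)=\epsilon+\Phi(y-d_n)+O(h\epsilon)\qquad\text{for }|y-d_n|\le\epsilon.
\end{equation}

\subsection*{Step 2: derivatives}
Assume $\Gamma(t)\le\lambda\alpha e^t/\ell$ up to some time. Applying \eqref{avg2} with $\omega^2=\ell e^{-t}(|\Psi_n(y)|+\epsilon^{1/3})$ gives
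\begin{equation}\label{slope}
|\partial_yD(t,y)|\le\lambda^4\Lambda^2\big(e^{(t-K)/2}|\Psi_n(y)|^{1/2}+\epsilon^{1/6}\big).
\end{equation}
By (P$_n$) and Lemma \ref{L2}, $\partial_yF=P_0-\frac12(p-A)\partial_yD$ with $|P_0|\le1+C\eta_n$.

Now take $\omega=\epsilon^{1/8}$ and $X(w)=\int_0^w\chi(w'/\omega)\,dw'$. Along a characteristic,
$$\frac d{dt}\big(X(w)\Psi_n(y)\big)=\chi(w/\omega)F\Psi_n+X(w)\,w\,\Psi_n'.$$
With \eqref{force2}, this gives $\int\chi(w/\omega)\Psi_n^2\,dt\le CK^2\omega$. By \eqref{slope} and H\"older's inequality, $\int\chi(w/\omega)|\partial_yD|\,dt\lesssim\epsilon^{1/32}$. Since $|D|+|\partial_tD|\le\epsilon^{2/5}$, identity \eqref{Q} yields
$$\partial_yF=P_0+P_1+\dot Q,\qquad\int|P_1|\,dt+K\sup|Q|=o(1).$$
By \eqref{lin}, $(\xi^2+\xi_1^2)^{1/2}$ grows at most like $Ce^{(1+C\eta_n)t}\le Ce^t$. The flow preserves area in $(y,w)$, so its inverse obeys the same bound. Thus $\Gamma(t)\le Ce^t\Gamma(0)$, which improves our assumption by \eqref{init}. This proves the first part of the lemma. From now on $S_n\le t^*$.

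\subsection*{Step 3: location of the mass}
Let $H_0$ be the initial value of $\frac12w^2+U_p^0(y)$ for a particle of the layer. Then $|H_0|\le C\ell$, and the particles with $|H_0|\le s$ have mass at most $Cms$. By \eqref{force2} and \eqref{small}, this energy changes by at most $CK^4\alpha=o(\sqrt\epsilon)$. The particles with $|H_0|\le\sqrt\epsilon$ have total mass at most $Cm\sqrt\epsilon$, and we need no other information about them.

A particle with $H_0<-\sqrt\epsilon$ stays in $y\le-|H_0|^{1/2}$. A particle with $H_0>\sqrt\epsilon$ has $w^2\ge H_0+(1-C\eta_n)y^2$ while $|y|\le2$. It passes the saddle, spends a bounded time in $y\ge1$, passes the saddle again and leaves to the left for good. Hence, for $d\le1$, it spends time at most $Cd/\sqrt{H_0}$ in $[-d,d]$. Moreover, it lies in $\{y\ge d\}$ only when $t\le\log(1/H_0)+\log(1/d)+C$.

Integrating over the particles, we find for $0<d\le3$
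\begin{equation}\label{O1}
\int_{-d}^d\mcN(0,y)\,dy\lesssim m(d+\sqrt\epsilon).
\end{equation}
Let $\sqrt\epsilon\le d\le1$. After time $K_0+\log d-C$, only particles with $|H_0|\lesssim\sqrt\epsilon+\epsilon/d^2$ visit $\{y\ge d\}$. Since $\int_0^{\epsilon/d^2}d\,H^{-1/2}\,dH=2\sqrt\epsilon$, it follows that
\begin{equation}\label{O2}
\int_d^{2d}\mcN(K_0+\log d-C,y)\,dy+\int_1^{z_*+1}\mcN(K_0-C,y)\,dy\lesssim m\sqrt\epsilon.
\end{equation}

\subsection*{Step 4: the density near the fold}
Let $\omega_1=\ell^{1/4}\sqrt\epsilon$. Consider a point $(t_1,y_1,w_1,p)$ with
$$t_1\in[K_0,K]\cup[K+\ell^2,K_1],\qquad|y_1-d_n|\le K_{n+1}^3r,\qquad|w_1|\le\omega_1.$$
Set $H=\frac12w_1^2+U_p^{K_0}(y_1)-\mcM(t_1)$ and
$$q=\tfrac12w_1^2+\Phi\big(y_1-d_n-r\zeta(t_1)\big).$$
By \eqref{wall} and \eqref{M},
\begin{equation}\label{H}
H=\epsilon(1+O(\ell^{1/2}))\ \text{ if }t_1\le K,\qquad H=H_*(t_1)+q+O(\ell^2\epsilon)\ \text{ otherwise}.
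\end{equation}
In both cases $H\asymp\epsilon$. We claim that $f$ vanishes at this point unless $|\Theta(H)-t_1|\le C\ell$, and that
\begin{equation}\label{density}
|f(t_1,y_1,w_1,p)-\psi_p(\Theta(H)-t_1)|\le C\lambda^{1/2}\ell^{1/4}\sup f.
\end{equation}

Follow the characteristic backward. By \eqref{force2} it stays within $O(h)$ of the zero-energy orbit until it reaches $y=1$, at time $t_1-\sigma_1+O(h)$. The energy $\frac12w^2+U_p^{K_0}$ changes at the rate $w(F+\partial_yU_p^{K_0})$. By \eqref{volt}, the work done by $\bar ve_n$ is $\mcM(t_1)+O(h^{1/2}\epsilon)$. By \eqref{force} and \eqref{O2}, the remaining work in $y\ge1$ is $\lesssim m\sqrt\epsilon+h^{1/2}\epsilon$.

Continue backward, until $t=0$ or $y=-2$, for as long as $w$ is within a factor $1\pm K^{-1}$ of
$$w^0(y)=\sqrt{2(H-U(y))}\asymp|y|+\sqrt\epsilon.$$
A point $d\in[\sqrt\epsilon,1]$ is then passed after time $K_0+\log d-C$. We estimate the work between $y$ and $1$ by \eqref{O1} on $[-|y|-\sqrt\epsilon,|y|+\sqrt\epsilon]$, and by \eqref{O2} on the dyadic intervals beyond. We also use \eqref{force} and \eqref{O1} to compare $U_p^{K_0}$ with $U_p^0$, and \eqref{coh} to compare $U_p^0$ with $U$. The result is
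$$|w^2-(w^0)^2|\lesssim m(|y|+\sqrt\epsilon)+h^{1/2}(y^2+\epsilon).$$
By \eqref{small}, $|w/w^0-1|\lesssim\ell^{3/2}$. This closes the continuity argument, and shows that the travel times agree with those given by $w^0$ up to $O(\ell^{5/4})$.

If the characteristic reaches $y=-2$, then at earlier times it lies further left, since the force there is negative. It therefore misses the layer. Otherwise, at time $0$ it is either far from $\gamma(0)$ or within $C\ell^{5/4}$ of $\gamma(\Theta(H)-t_1)$. At time $0$ the layer lies within $C\ell$ of $\gamma(0)$ and has Lipschitz constant $C\lambda^{1/2}\ell^{-1}\sup f$. The claim follows.

\subsection*{Step 5: the profile}
Fix $y=d_n+rz$ with $|z|\le K_{n+1}^3$. We compute $\partial_yD(K_1,y)$ up to an error $\lambda^C\Lambda^{1/2}$, which is admissible in \eqref{profile}.

By \eqref{slope}, the interval $[0,K_0]$ contributes $O(\lambda^4)$. By \eqref{avg2} with $\omega=\sqrt\delta$, any interval of length $C\ell^{1/2}$ contributes $\lesssim\ell^{1/2}$. This applies to $[K,K+\ell^2]$ and to the interval $|t-\Theta(\epsilon)|\le C\ell^{1/2}$. At the remaining times in $[K_0,K]$, Step 4 and \eqref{H} show that no particle above $y$ has $|w|\le\omega_1$. So these times contribute $\lesssim\alpha/\omega_1\lesssim\ell^{1/4}$.

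On $[K+\ell^2,K_1]$ we compare $f$ with $\bar f=\psi_p(-\kappa q)$, which is supported in $|q|\le C\delta$ and hence in $|w|\le\omega_1$. By \eqref{Theta} and \eqref{H},
$$\Theta(H)-t=-\kappa q\,(1+O(\Lambda^{-1}))+O(\ell^2).$$
So \eqref{density} gives $\int|f-\bar f|\,dp\le C\lambda^{1/2}\alpha/\Lambda$ for $|w|\le\omega_1$.

Apply \eqref{avg} with $\omega=(\delta/\Lambda)^{1/2}$. At this $y$ we have $F=-\Phi+O(h)$ and $p-A=\bar v+O(h)$. Since $w\partial_y\bar f=\Phi\partial_w\bar f$, we also have the exact identity
$$\partial_y\int\bar f\,dw=\int\big(\chi(\tfrac w\omega)\partial_y\bar f-\Phi\theta_\omega'\bar f\big)\,dw.$$
Both $\int|\partial_yf|\,dp$ and $\int|\partial_y\bar f|\,dp$ are at most $C\lambda\alpha/\delta$, and the time interval has length at most $\Lambda^{-1}$. Hence replacing $j$ by $\bar v\iint\bar f\,dw\,dp$ causes an error of at most
$$\frac C\Lambda\Big(\frac{\omega\lambda\alpha}\delta+\frac{\lambda^{1/2}\alpha}{\Lambda\omega}+\frac\alpha{\omega_1}+\frac{h\alpha}\omega\Big)+CK\alpha\le\lambda^C\Lambda^{1/2}.$$
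The contribution of $\bar f$ on $[K,K+\ell^2]$ is negligible by the same identity.

It remains to integrate $\bar f$. Change variables from $(t,w)$ to $(\zeta,q)$ and use \eqref{abel}:
$$\int_K^{K_1}\!\!\iint\bar f\,dw\,dp\,dt=c_\zeta\sqrt{\frac2{\Phi r}}\iint\psi_p(-\kappa q)\,J\Big(z-\frac q{\Phi r}\Big)\,dq\,dp,$$
where
$$J(x)=\int_x^\lambda\frac{C_\Psi+\varphi(\zeta)}{\sqrt{\zeta-x}}\,d\zeta=2C_\Psi\sqrt{\lambda-x}-\Psi(x)-3.$$
On the support, $|q|/r\le C/\lambda$, so $J'(z-q/(\Phi r))=-\Psi'(z)+O(\lambda^{-1/2})$. Differentiating in $y=d_n+rz$, we obtain
$$-\tfrac12\bar v\,\partial_yD(K_1,y)=\frac{\bar v^2c_\zeta}{\sqrt{2\Phi}\,\kappa r^{3/2}}\Big(\iint\psi_p\,ds\,dp\Big)\big(\Psi'(z)+O(\lambda^{-1/2})\big)+O(\lambda^C\Lambda^{1/2}).$$
Since $\Delta_a=0$, the coefficient equals $\Lambda/\lambda$. This is \eqref{profile}, and the proof of Lemma \ref{L5} is complete. \qed

\end{document}
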